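\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cR}{\mathcal R}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\fB}{\mathfrak B}
\newcommand{\sS}{\mathsf S}

\title[The Lax--Friedrichs scheme for the Riemann problem]{Convergence of the Lax--Friedrichs scheme to generic Riemann solutions, and discrete shock profiles of arbitrary speed}
\author{Claude}
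\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the Lax--Friedrichs scheme, at a fixed Courant number, converges with the optimal rate $h^{1/2}$ in $L^1$ for every small Riemann problem of the full Euler equations. The same holds for every analytic strictly hyperbolic system whose fields are genuinely nonlinear or have straight contact curves. No bound on the numerical solution is assumed. We also show that every weak Lax shock has a discrete profile, with no rationality or Diophantine condition on its speed. Convergence follows from the time-asymptotic stability of the superposition of discrete shocks, contact waves and rarefactions. The proof carries the method of contraction with shifts to the lattice, and couples it with a corrector for the waves that a shock emits as it crosses the grid.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

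Consider a system of $d\ge2$ conservation laws with Riemann data,
\begin{equation}\label{CL}
u_t+f(u)_x=0,\qquad u(0,x)=u_-\ \ (x<0),\qquad u(0,x)=u_+\ \ (x\ge0),
\end{equation}
and its approximation by the Lax--Friedrichs scheme \cite{Lax54}. We fix the ratio $\Delta t/\Delta x$ and absorb it into $f$, so that $\Delta t=\Delta x=h$. With the notation
\[
\av{\phi}(x)=\tfrac12\big(\phi(x+1)+\phi(x-1)\big),\qquad \nabla\phi(x)=\tfrac12\big(\phi(x+1)-\phi(x-1)\big),
\]
the scheme reads
\begin{equation}\label{LF}
u^{n+1}=\cL u^n:=\av{u^n}-\nabla f(u^n)\quad\text{on }\Z,\qquad u_h(t,x):=u^{\lfloor t/h\rfloor}(\lfloor x/h\rfloor).
\end{equation}
We work near a state $u_*$ under the following hypotheses.
\begin{itemize}
\item[(H1)] The flux $f$ is real analytic, and $A=Df$ has eigenvalues $-1<\lambda_1<\dots<\lambda_d<1$.
\item[(H2)] Each field is either genuinely nonlinear, or linearly degenerate with straight integral curves.
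\end{itemize}
The bound $|\lambda_i|<1$ is the CFL condition. The main example is the full Euler system for a polytropic gas, in Eulerian or Lagrangian coordinates. Its contact curves, on which velocity and pressure are constant, are lines in the conserved variables.

Our goal is to prove that $u_h$ converges to the solution of \eqref{CL}. Since $u^n$ does not depend on $h$, this is a question about the behavior of \eqref{LF} as $n\to\infty$.

For scalar laws the scheme is monotone, and Kuznetsov \cite{Kuz} obtained the rate $h^{1/2}$. For $2\times2$ systems with invariant regions, compensated compactness gives convergent subsequences \cite{DiP,DCL}. The trace theorem of Talamini \cite{Tal} and the uniqueness theorem of Chen--Krupa--Vasseur \cite{CKV} now give a way to identify their limits. Bounds on the total variation are known when all wave curves are straight \cite{LT,BJ}. For general systems such bounds hold for artificial viscosity \cite{BB} and for the semidiscrete upwind scheme \cite{Bia}, but Baiti--Bressan--Jenssen \cite{BBJ} showed that they can fail once time is discretized as well. To our knowledge, the convergence of \eqref{LF} for the full Euler system has remained open even for a weak shock tube.

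The obstacle lies in the shocks. A \emph{discrete shock profile} of speed $\sigma$ is a solution of
\begin{equation}\label{DSP}
U(\xi-\sigma)=\cL U(\xi),\qquad U(-\infty)=u_l,\qquad U(+\infty)=u_r .
\end{equation}
Scalar profiles were studied by Jennings \cite{Jen}. For systems, Majda--Ralston \cite{MR} constructed weak profiles for rational $\sigma$, with a smallness condition that depends on the denominator. Liu--Yu \cite{LY} constructed profiles for Diophantine $\sigma$ and proved their stability. The remaining speeds pose a small divisor problem, for which we refer to Serre's survey \cite{Ser}. Further stability results, for one or several discrete shocks, are in \cite{LX,Ying,Coe}. None of these works combines a shock with a rarefaction.

For the Navier--Stokes--Fourier system, the combination of a shock, a contact wave and a rarefaction was treated by Kang--Vasseur--Wang \cite{KVW}. See \cite{Meng,KMV} for extensions of their method to general viscous systems. We use that method here for the fully discrete problem.

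\medskip\noindent{\bf The Riemann solution:}
By \cite{Lax57}, the solution $u^{\rm Rie}(x/t)$ of \eqref{CL} consists of constant states $u_-=u_0,u_1,\dots,u_d=u_+$. The states $u_{p-1}$ and $u_p$ are joined by a Lax shock of speed $\sigma_p$, a rarefaction, or a contact discontinuity of speed $\sigma_p$. Let $r_i,\ell_i$ be dual bases of eigenvectors of $A$. For a genuinely nonlinear field we take $D\lambda_p\cdot r_p=1$ and define the strength $\delta_p=|\lambda_p(u_p)-\lambda_p(u_{p-1})|$. For a degenerate field we take $|r_p|=1$, oriented so that $u_p-u_{p-1}=\delta_pr_p(u_p)$ with $\delta_p\ge0$. Waves of zero strength are omitted.

\begin{theorem}\label{thm:conv}
Assume {\rm(H1)--(H2)}. There exist $\delta_0,C>0$ such that, if $|u_\pm-u_*|\le\delta_0$, the scheme \eqref{LF} with the data \eqref{CL} is defined for all $n$, and
\[
\|u_h(t,\cdot)-u^{\rm Rie}(\cdot/t)\|_{L^1(\R)}\le C\big(\sqrt{ht}+h\big)\qquad\text{for all }t,h>0 .
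\]
Moreover, $u_h\to u^{\rm Rie}$ locally uniformly in $\{t>0\}$ away from the shocks and contact discontinuities.
\end{theorem}

\noindent{\bf Discrete ansatz:}
The next two theorems describe the numerical solution at the scale of the grid.

\begin{theorem}\label{thm:dsp}
Assume {\rm(H1)}. Every Lax shock $(u_l,u_r,\sigma)$ of a genuinely nonlinear field, with $u_l,u_r$ close enough to $u_*$, has a continuous profile $U:\R\to\R^d$ solving \eqref{DSP}. If $\delta$ is the strength of the shock, then $U-u_l\in L^2(\R_-)$, $U-u_r\in L^2(\R_+)$, and
\[
U(\xi)=\frac{u_l+u_r}2+\frac{u_r-u_l}2\tanh\frac{\delta\xi}{2(1-\sigma^2)}+O(\delta^2)\quad\text{uniformly in }\xi .
\]
\end{theorem}

The scheme splits into two independent copies that are translates of each other. From now on we keep the copy on $\Lambda_n=\{x\in\Z:\ x\equiv n \bmod 2\}$.

\begin{theorem}\label{thm:stab}
Assume {\rm(H1)--(H2)}. There exist $\delta_0,\eps_0>0$ such that the following holds. Let $|u_\pm-u_*|\le\delta_0$ and
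\[
\sum_{x\in\Lambda_0,\,x<0}|u^0(x)-u_-|^2+\sum_{x\in\Lambda_0,\,x\ge0}|u^0(x)-u_+|^2\le\eps_0^2 .
\]
Then $u^n$ is defined for all $n$, and
\[
\lim_{n\to\infty}\ \sup_{x\in\Lambda_n}\Big|u^n(x)-u_--\sum_{p}\big(W^n_p(x)-u_{p-1}\big)\Big|=0,
\]
where the waves $W_p^n$ are as follows.
\begin{itemize}
\item For a shock, $W_p^n(x)=U_p(x-\sigma_pn-X_{p,n})$. Here $U_p$ is given by Theorem \ref{thm:dsp}, and the shift satisfies $\delta_p\sum_n|X_{p,n+1}-X_{p,n}|^2\le1$.
\item For a rarefaction, $W_p^n(x)$ is the centered wave evaluated at $x/n$.
\item For a contact, $W^n_p$ runs monotonically along the segment $[u_{p-1},u_p]$. For every $\eps>0$ it converges to the respective end states uniformly on $|x-\sigma_pn|\ge\eps n$.
\end{itemize}
\end{theorem}

\begin{remark}
The rate in Theorem \ref{thm:conv} cannot be improved. For a single contact discontinuity, $u^n$ is a binomial distribution function, of width $\sqrt n$.
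\end{remark}

\begin{remark}
If all eigenvalues lie in $(0,1)$, the Godunov scheme is $u_j^{n+1}=u^n_j-f(u^n_j)+f(u^n_{j-1})$. In the variable $x=2j-n$ this is \eqref{LF} with the flux $2f(u)-u$. The three theorems therefore apply to it too. We make no claim for large Riemann data, general $BV$ data, or curved contact curves.
\end{remark}

\noindent{\bf The method of contraction with shifts on a lattice:}
In \cite{KVW}, following \cite{KV}, the perturbation of a shock is estimated in $L^2$ without passing to its antiderivative. A shift damps its mean against the profile, a sharp Poincar\'e inequality absorbs the rest of the compression, and a monotone weight controls the other families. This estimate is compatible with those for rarefactions and contacts. Lemma \ref{lem:lead} is its discrete form.

We choose weights family by family, as in Goodman \cite{Goo}, and we add a transversal interaction functional of the kind used in \cite{BB}. For this reason no entropy is needed. Contact waves are transported by the perturbed characteristic speed, in the spirit of \cite{SV}, and a quadratic weight takes the place of the heat kernel estimate of \cite{HLM}.

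The new difficulty is resonance with the grid. Heuristically, a shock emits waves at the frequencies $\omega_k=k\pi(1-\sigma)$ modulo $2\pi$. At distance $\xi$, such a wave has size proportional to $|\omega_k|e^{-c\omega_k^2|\xi|}$. Its $L^1$ norm contains a small divisor, but its $L^2$ norm does not, and quadratic terms map $L^2$ back to $L^1$. This leads to Theorem \ref{thm:dsp}. A similar use of $L^1$ and $L^2$ appears in bifurcation problems without a spectral gap \cite{KS,TZ}. For stability, the exact profile cannot simply be shifted, since moving its long tail rigidly brings the small divisors back. We build instead a tail that depends on the whole past of the shift.

Section \ref{sec:pre} describes the three types of waves. Section \ref{sec:main} defines the shifts and derives Theorems \ref{thm:conv} and \ref{thm:stab} from an a priori estimate, which is proved in Section \ref{sec:energy}. Section \ref{sec:cor} constructs the tail and proves Theorem \ref{thm:dsp}.

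\section{Preliminaries}\label{sec:pre}

In this section we consider a single $p$-wave of strength $\delta$ from $u_l$ to $u_r$. Throughout the paper, the constants $c,C$ and those implicit in $\lesssim$ and $O(\cdot)$ do not depend on time or on the wave strengths.

\subsection{Approximate rarefaction wave}
Following \cite{MN}, let $b$ solve $b_t+bb_x=0$ with $b(0,x)=\lambda_p(u_l)+\frac\delta2(1+\tanh x)$. Let $w^n(x)$ be the point of the rarefaction curve at which $\lambda_p=b(n,x)$, and set $\mu=\nabla b(n,\cdot)\ge0$.

\begin{lemma}\label{lem:rar}
We have $\nabla w^n=\mu\,(r_p(u_l)+O(\delta))$ and
\[
\|w^{n+1}-\cL w^n\|_{\ell^1}\lesssim\min\{\delta,(1+n)^{-1}\}.
\]
At distance $L$ from the fan, $w^n$ is within $C\delta e^{-2L}$ of the end state. The difference between $w^n$ and the centered wave is bounded in $\ell^1$ and tends to zero uniformly.
\end{lemma}

\begin{proof}
By the method of characteristics, $b_x$ is positive and unimodal, with maximum at most $\min\{\delta,1/t\}$. Hence $\|b_{xx}\|_{L^1}+\|b_x\|_{L^2}^2\lesssim\min\{\delta,1/t\}$. Since $w^{n+1}(x)=w^n(x-b(n+1,x))$, the residual at $x$ is bounded by $C\int_{x-1}^{x+1}(|b_{xx}|+b_x^2)(n,\cdot)$. The $\ell^1$ comparison follows from the $L^1$ contraction for the Burgers equation. The other assertions are standard; see \cite{MN} or \cite[Lemma 2.1]{KVW}.
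\end{proof}

\subsection{Discrete contact wave}
The flux is affine on $[u_l,u_r]$. Given small functions $\vartheta^n$ on $\Lambda_{n+1}$, define
\begin{equation}\label{contact}
s^0=\delta\mathbf 1_{x\ge0},\qquad s^{n+1}=\av{s^n}-(\sigma+\vartheta^n)\nabla s^n,\qquad w^n=u_l+s^nr_p(u_l),\qquad\mu=\nabla s^n .
\end{equation}
Then $w^{n+1}-\cL w^n=-\vartheta^n\mu\, r_p(u_l)$.

\begin{lemma}\label{lem:con}
The function $s^n$ is nondecreasing from $0$ to $\delta$, and
\begin{equation}\label{conL1}
\|s^n-\delta\mathbf 1_{x\ge\sigma n}\|_{\ell^1}\le C\delta\sqrt{n+1}+\sum_{m<n}\|\vartheta^m\nabla s^m\|_{\ell^1}.
\end{equation}
If $|\vartheta^n|\le\eps$ for $n\ge n_0$, then there is $\kappa=\kappa(\eps)>0$ such that
\[
s^n(x)\le C_{n_0}\delta e^{\kappa(x-(\sigma-2\eps)n)},\qquad\delta-s^n(x)\le C_{n_0}\delta e^{-\kappa(x-(\sigma+2\eps)n)} .
\]
\end{lemma}

\begin{proof}
The value $s^{n+1}(x)$ is a convex combination of $s^n(x\pm1)$. This gives monotonicity and a comparison principle, and the two exponentials are supersolutions for small $\kappa$. When $\vartheta=0$ the evolution is an $\ell^1$ contraction and $s^n/\delta$ is a binomial distribution function. Duhamel's formula then gives \eqref{conL1}.
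\end{proof}

\subsection{Discrete shock wave}
We first solve \eqref{DSP} to any order in $\delta$.

\begin{lemma}\label{lem:app}
Fix $N\ge20$. For small $\delta$ there exist smooth functions $y:\R\to(0,1)$, $\bar U$ and $g$, with $y(0)=\frac12$, $\bar U(-\infty)=u_l$ and $\bar U(+\infty)=u_r$, such that
\begin{equation}\label{app}
\bar U(\xi-\sigma)-\cL\bar U(\xi)=\nabla g(\xi),\qquad |\partial^kg|\lesssim\delta^Ny(1-y)\quad(0\le k\le8).
\end{equation}
With $\mu:=\delta y'$, they satisfy $|\partial^k\bar U|\lesssim\delta^{k-1}\mu$ for $1\le k\le8$, and
\begin{equation}\label{app2}
y'=\frac{\delta\,y(1-y)}{1-\sigma^2}(1+O(\delta)),\quad \bar U'=-\mu\,(r_p(u_l)+O(\delta)),\quad\lambda_p(\bar U)-\sigma=\delta(\tfrac12-y)+O(\delta^2).
\end{equation}
\end{lemma}

\begin{proof}
Recall that $u_r=u_l-\delta r_p(u_l)+O(\delta^2)$ and $\sigma=\lambda_p(u_l)-\delta/2+O(\delta^2)$ depend smoothly on $(u_l,\delta)$. Let $m_N$ be the Taylor polynomial of degree $N$ of
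\[
\frac{e^{-\sigma s}-\cosh s}{\sinh s}=-\sigma-\frac{1-\sigma^2}2s+\cdots .
\]
We look for an approximate solution of $f(V)-f(u_l)+m_N(\partial)(V-u_l)=0$ in the form
\[
V=u_l+y(u_r-u_l)+\delta^2y(1-y)\Psi(y),\qquad y'=\delta y(1-y)q(y),\qquad\ell_p(u_l)\cdot\Psi=0 .
\]
By the Rankine--Hugoniot condition the equation is divisible by $\delta^2y(1-y)$. With coefficients evaluated at $u_l$, it becomes
\[
(A-\lambda_p)\Psi+\tfrac12(1-\sigma^2)\,q\,r_p=\tfrac12D^2f(r_p,r_p)+\delta\mathcal N .
\]
Here $\mathcal N$ is a smooth function of $u_l,\delta,y$ and of finitely many $y$-derivatives of $(\Psi,q)$. The left side is an invertible matrix applied to $(\Psi,q)$. After $N$ Picard iterations we obtain smooth functions on $[0,1]$ that solve the equation up to $O(\delta^N)$ in every $C^k$, with $(1-\sigma^2)q=1+O(\delta)$.

Let $t_N$ be the Taylor polynomial of degree $N$ of $s/\sinh s$, and let $W'=t_N(\partial)(V-u_l)$. Set
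\[
\bar U=u_l+\nabla W,\qquad g=W(\cdot-\sigma)-\av W+f(\bar U)-f(u_l).
\]
The identity in \eqref{app} holds by construction. Since $|\partial^kV|\lesssim\delta^{k+1}y(1-y)$ for $k\ge1$, Taylor's formula bounds $\bar U-V$, $g$ and their derivatives by $C\delta^Ny(1-y)$.
\end{proof}

The residual $\nabla g$ is small, but it does not decay in time. The next proposition removes it along an arbitrary shift. For a real sequence $(X_n)_{n\ge0}$, write
\[
\beta_n=X_{n+1}-X_n,\qquad\xi=\xi(n,x)=x-\sigma n-X_n .
\]
For a lattice function $\phi(n,x)$ and $\alpha\in\Z$, let $\phi_\alpha$ be its restriction to the points where $\xi\in[\alpha,\alpha+1)$. Set $\|\phi\|_{a,b}=\big\|\,\|\phi_\alpha\|_{\ell^b}\big\|_{\ell^a_\alpha}$.

\begin{proposition}\label{prop:cor}
Let $N$ be large and $\delta$ small. Suppose that $|\beta_n|\le1$ and $\|\beta\|_{\ell^2}\le\delta^{-1}$. Then there are functions $z^n:\Lambda_n\to\R^d$, with $z^n$ depending only on $X_0,\dots,X_n$, such that $\tilde w^n=\bar U(\xi)+z^n$ satisfies
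\begin{gather}
\tilde w^{n+1}-\cL\tilde w^n=\bar U(\xi-\sigma-\beta_n)-\bar U(\xi-\sigma)+\varrho^n\quad\text{on }\Lambda_{n+1},\label{cor1}\\
\|z\|_{2,\infty}+\|\nabla z\|_{1,\infty}+\|\varrho\|_{1,2}\le\delta^{10}.\label{cor2}
\end{gather}
Moreover, $\sup_{\Lambda_n}|\tilde w^n-U(\xi)|\to0$ as $n\to\infty$, where $U$ is the profile of Theorem \ref{thm:dsp}.
\end{proposition}

The proof is given in Section \ref{sec:cor}, which does not use Sections \ref{sec:main} and \ref{sec:energy}.

\subsection{Weighted Poincar\'e inequality}
We use the following inequality from \cite[Lemma 2.9]{KV}, valid whenever the right side is finite:
\begin{equation}\label{poin}
\int_0^1V^2\,dy-\Big(\int_0^1V\,dy\Big)^2\le\frac12\int_0^1y(1-y)|V_y|^2\,dy .
\end{equation}

\section{Proof of Theorems \ref{thm:conv} and \ref{thm:stab}}\label{sec:main}

\subsection{Construction of the shifts}
Let $c_1$ be one tenth of the smallest gap between the $\lambda_i(u_*)$. We attach the index $p$ to the objects of Section \ref{sec:pre}. For a shock we truncate the corrector:
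\[
w_p^n=\bar U_p(\xi_p)+z_p^n\mathbf 1_{|\xi_p|\le c_1n},\qquad X_{p,0}=0 .
\]
The ansatz, the perturbation and its components are
\[
\bar u^n=u_-+\sum_p(w^n_p-u_{p-1}),\qquad v^n=u^n-\bar u^n,\qquad v_i^n=\ell_i(\bar u^n)\cdot v^n .
\]
Suppose these are known at time $n$. For a shock, let $V_p$ be the piecewise linear interpolant of $v^n_p$, viewed as a function of $y=y_p(\xi_p)\in(0,1)$. We define
\begin{equation}\label{shift}
\beta_{p,n}=\int_0^1V_p\,dy\quad\text{(shocks)},\qquad
\vartheta_p^n=\sum_{j\ne p}(\lambda_j-\lambda_p)\,(\ell_p\cdot Dr_j\,r_p)\,\av{v_j^n}\quad\text{(contacts)},
\end{equation}
with coefficients evaluated at $\av{\bar u^n}$. This determines $X_{p,n+1}$ and $s_p^{n+1}$, and hence $\bar u^{n+1}$. To apply Proposition \ref{prop:cor}, we extend the shift by a constant after the last time at which it is known. Later steps do not change the earlier values of $z_p$.

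\subsection{A priori estimates}
\noindent$\bullet$ {\bf Notation:} Quantities attached to step $n$ are evaluated at $x\in\Lambda_{n+1}$, and $\sum$ without an index is the sum over these $x$. The superscript $+$ denotes the value at $(n+1,x)$. The subscripts $L$ and $R$ denote the values at $(n,x-1)$ and $(n,x+1)$. In pointwise bounds, $|v|$ and $|v_j|$ stand for the larger of these two values, and $|\nabla v|^2=\sum_j|\nabla v_j|^2$. Eigenvalues and eigenvectors without a subscript $L,R$ and outside $\av\cdot$ or $\nabla$ are evaluated at $\av{\bar u}$. Set
\[
E_n=\sum_i\|v_i^n\|_{\ell^2}^2,\qquad D=\sum|\nabla v|^2,\qquad T=\sum_p\sum_{j\ne p}\sum\mu_p|v_j|^2 .
\]

\begin{proposition}\label{prop:apriori}
There exist $C_0,\eps_1>0$ such that the following holds for all small $\delta_0$. Suppose that the construction has been carried out up to time $n_1$, with $E_n\le\eps_1^2$ for $n\le n_1$, and with $\sum_{n<n_1}\beta_{p,n}^2\le\delta_p^{-2}$ for every shock. Then
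\begin{equation}\label{apriori}
\max_{n\le n_1}E_n+\sum_{n<n_1}\Big(D+T+\sum_{\rm shocks}\delta_p\beta_{p,n}^2\Big)\le C_0\big(E_0+\delta_0^{1/4}\big).
\end{equation}
\end{proposition}

\subsection{Conclusion}
Initially $E_0\lesssim\eps_0^2+\delta_0$. At each step $|\beta_{p,n}|+|\vartheta_p^n|\lesssim E_n^{1/2}$ and $\|\bar u^{n+1}-\cL\bar u^n\|_{\ell^2}\lesssim\delta_0$, so that $E_{n+1}\lesssim E_n+\delta_0^2$. For small $\eps_0$ and $\delta_0$, the bound \eqref{apriori} at time $n_1$ therefore implies the hypotheses of the proposition at time $n_1+1$. By induction, \eqref{apriori} holds for all $n_1$.

In particular $D\to0$, and so $\|v^n\|_{\ell^\infty}^4\lesssim E_nD\to0$. Then $\vartheta^n_p\to0$ uniformly, and Lemma \ref{lem:con} localizes the contact waves. The part of $z^n_p$ removed by the truncation tends to zero uniformly, by \eqref{cor2}. Together with Lemma \ref{lem:rar} and the last assertion of Proposition \ref{prop:cor}, this proves Theorem \ref{thm:stab}. Since $X_{p,n}=o(n)$, the locally uniform convergence in Theorem \ref{thm:conv} follows as well.

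For the data \eqref{CL}, $u^n(x)=u^{\rm Rie}(x/n)$ when $|x|>n+1$. On $|x|\le n+1$, the functions $v^n$ and $z_p^n$ have $\ell^1$ norm $O(\sqrt n)$, by the Cauchy--Schwarz inequality. The $\ell^1$ distance from $\bar U_p(\xi_p)$ to the inviscid shock is $O(1+\delta_p|X_{p,n}|)=O(\sqrt n)$. A rarefaction contributes $O(1)$. A contact contributes $O(\sqrt n)$ by \eqref{conL1}, because $\sum|\vartheta_p|\mu_p\lesssim T^{1/2}$. Thus $\|u^n-u^{\rm Rie}(\cdot/n)\|_{\ell^1}\lesssim\sqrt n$ for $n\ge1$. Since $u^{\rm Rie}$ has bounded variation, rescaling gives Theorem \ref{thm:conv}.\qed

\section{Energy estimates}\label{sec:energy}

We assume the hypotheses of Proposition \ref{prop:apriori}. Sums over $n$ run over $n<n_1$. We write GNL and LD for the sets of genuinely nonlinear and linearly degenerate fields. Besides $D$ and $T$, we use
\[
G=\sum_{p\in\rm GNL}\sum\mu_p\av{v_p}^2,\qquad K=\sum_{p\in\rm LD}\sum\mu_p^2|v_p|^2,\qquad I=\sum_{j\ne k}\sum|v_j|^2|v_k|^2 .
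\]
Note that
\begin{equation}\label{sob}
\sum\mu_p\lesssim\delta_p,\qquad\|v\|_{\ell^\infty}^4\lesssim\eps_1^2D,\qquad\sum|v|^6\lesssim\eps_1^4D .
\end{equation}

\subsection{Wave interaction estimates}
Let $R=\bar u^{n+1}-\cL\bar u^n$. Put $\iota_p=-1$ for a shock and $\iota_p=1$ otherwise.

\begin{lemma}\label{lem:int}
We have
\begin{align}
\nabla\bar u&=\sum_p\iota_p\mu_pr_p+O\Big(\delta_0\sum_{p\in\rm GNL}\mu_p+\gamma+\rho\Big),\label{dec1}\\
R&=\sum_{\rm shocks}\beta_p\mu_p\,(r_p+O(\delta_0))-\sum_{\rm contacts}\vartheta_p\mu_pr_p+R^0,\label{dec2}
\end{align}
where
\[
\rho=\sum_{\rm shocks}\big(|\nabla z_p|\mathbf 1_{|\xi_p|\le c_1n}+R_p^{\rm e}\big),\qquad
|R^0|\lesssim\gamma+R^{\rm r}+\sum_{\rm shocks}\big(|\varrho_p|\mathbf 1_{|\xi_p|\le c_1n}+R^{\rm e}_p\big).
\]
The nonnegative functions $\gamma,R^{\rm r},R_p^{\rm e}$ satisfy
\[
\sum_n\|\gamma\|_{\ell^2}\lesssim\delta_0,\qquad\sum_n\|R^{\rm r}\|_{\ell^1}^{4/3}\lesssim\delta_0^{1/3},\qquad\sum_n\|R_p^{\rm e}\|_{\ell^2}^2\lesssim\delta_p^{20},
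\]
and $R_p^{\rm e}$ is supported where $\big||\xi_p|-c_1n\big|\le4$. For a contact, $\mu_p|\bar u-w_p|\le\gamma$.
\end{lemma}

\begin{proof}
Let $u_{q|p}$ be the end state of the $q$-wave that faces the $p$-wave. Then $\bar u-w_p=\sum_{q\ne p}(w_q-u_{q|p})$. Set
\[
\gamma=\sum_{p\ne q}|\nabla w_p|\max_{x\pm1}|w_q-u_{q|p}|+\sum_{\rm shocks}|\nabla g_p(\xi_p)|\mathbf 1_{|\xi_p|\ge c_1n-4}.
\]
By the mean value theorem, $|\nabla(f(\bar u)-\sum_pf(w_p))|\lesssim\gamma$.

We have $\|\nabla w_p\|_{\ell^2}\lesssim\delta_p$. Outside the sector $|x-\lambda_p(u_*)n|\le2c_1n$, both the distance from $w_p$ to its end state and the $\ell^2$ norm of $\nabla w_p$ are $O(\delta_pe^{-c\delta_pn})$. This follows from Section \ref{sec:pre}, since $|\beta_p|+|\vartheta_p|\lesssim\eps_1$. For each pair $p\ne q$, split the line halfway between the two sectors. This gives $\|\gamma\|_{\ell^2}\lesssim\delta_0\sum_q\delta_qe^{-c\delta_qn}$, whose sum over $n$ is $O(\delta_0)$.

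The term $R^{\rm r}$ collects the residuals in Lemma \ref{lem:rar}. The term $R_p^{\rm e}$ collects the values of $|z_p|$ in the stencils cut by the truncation. Each interval $[\alpha,\alpha+1)$ meets these stencils for a bounded number of steps, so \eqref{cor2} bounds $R_p^{\rm e}$. The leading terms come from \eqref{contact}, \eqref{app2} and \eqref{cor1}.
\end{proof}

We collect the errors and the total size in
\[
\cR=\sum\big(|R^0||v|+|R^0|^2+(\gamma+\rho)|v|^2\big),\qquad
\cM=\max_{n\le n_1}E_n+\sum_n(D+G+T+K+I+\cR).
\]

\subsection{Energy identity for each family}
Let $|v|_p=\sum_{j\ne p}|v_j|$ if $p\in{\rm LD}$, and $|v|_p=|v|$ if $p\in{\rm GNL}$. Let $|v|_\circ=\min_p|v|_p$ and $\nu=|\nabla\bar u|+|R|$.

\begin{lemma}\label{lem:id}
The densities $e_i=v_i^2$ satisfy
\begin{equation}\label{id}
e_i^+=\av{e_i}-\nabla(\tilde\lambda_ie_i)+S_i,
\end{equation}
where $\tilde\lambda_i=\lambda_i(\bar u)+O(|v|_i)$ and
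\begin{equation}\label{Si}
\begin{aligned}
S_i={}&-(1-\lambda_i^2)|\nabla v_i|^2-(D\lambda_i\cdot\nabla\bar u)\av{v_i}^2\\
&+2\av{v_i}\sum_j\av{v_j}\,\ell_i\cdot Dr_j(A-\lambda_j)\nabla\bar u-2\av{v_i}\,\ell_i\cdot R+O(\mathcal E),\\
\mathcal E={}&|\nabla v|\Big(|v||\nabla v|+\sum_{j\ne k}|v_j||v_k|+|v|^3+\nu|v|+|R|\Big)\\
&+\nu^2|v|^2+|R|^2+|R||v|^2+|\nabla\bar u||v|^2|v|_\circ .
\end{aligned}
\end{equation}
\end{lemma}

\begin{proof}
Let $Q=f(\bar u+v)-f(\bar u)-A(\bar u)v$ and $m_j=\av{v_j}-\nabla(\lambda_jv_j)$. The product rules $\av{ab}=\av a\av b+\nabla a\nabla b$ and $\nabla(ab)=\av a\nabla b+\av b\nabla a$ give
\[
v^+=\sum_j\big(m_j\av{r_j}-\av{\lambda_jv_j}\nabla r_j+\nabla v_j\nabla r_j\big)-\nabla Q-R .
\]
Multiply by $\ell_i(\bar u^+)$ and use $\av{\bar u}-\bar u^+=A\nabla\bar u-R+O(\nu^2)$. We find $v_i^+=m_i+k_i$, with
\[
k_i=\sum_j\av{v_j}\,\ell_i\cdot Dr_j(A-\lambda_j)\nabla\bar u-\ell_i\cdot(\nabla Q+R)+O\big(\nu|\nabla v|+\nu^2|v|+|R||v|+\nu|R|\big).
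\]
Since $|m_i-\av{v_i}|\lesssim|\nabla v|+\nu|v|$ and $|k_i|\lesssim\nu|v|+|v||\nabla v|+|R|$, we have $e_i^+=m_i^2+2\av{v_i}k_i+O(\mathcal E)$. Expanding the square gives the exact identity
\[
m_i^2=(1-\nabla\lambda_i)\big(\av{e_i}-\nabla(\lambda_ie_i)\big)-(1+\lambda_{i,L})(1-\lambda_{i,R})|\nabla v_i|^2 .
\]
This accounts for all the terms except $-2\av{v_i}\ell_i\cdot\nabla Q$.

Regard $Q$ as a function of $(\bar u,v_1,\dots,v_d)$. If $p\in{\rm LD}$, then $f$ is affine along the line through $\bar u$ in the direction $r_p(\bar u)$, by (H2). So $Q$ vanishes for every $\bar u$ when $|v|_p=0$. Hence $\partial_{\bar u}Q=O(|v||v|_\circ)$. With $b_{ijk}=\ell_i\cdot D^2f(r_j,r_k)$, it follows that
\[
2\av{v_i}\,\ell_i\cdot\nabla Q=2\sum_{j,k}b_{ijk}\av{v_i}\av{v_j}\nabla v_k+O(\mathcal E)
=\nabla\Big(e_i\Big(\tfrac23b_{iii}v_i+2\sum_{k\ne i}b_{iik}v_k\Big)\Big)+O(\mathcal E).
\]
In the second equality we used that $b_{ppp}\equiv0$ for $p\in{\rm LD}$. The inner bracket defines $\tilde\lambda_i-\lambda_i(\bar u)$.
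\end{proof}

\subsection{Leading order estimates}

\begin{lemma}\label{lem:lead}
For every shock, $\delta_p\beta_p^2\lesssim G+D$. Moreover,
\begin{gather}
E_{n+1}-E_n+c\,(D+G)\lesssim T+K+I+\cR,\label{lead}\\
\sum_n\sum_i\|S_i\|_{\ell^1}\lesssim\cM .\label{Sabs}
\end{gather}
\end{lemma}

\begin{proof}
$\bullet$ {\bf Shocks.} On $(x-1,x+1)$, the interpolant $V_p$ has mean $\av{v_p}$ and slope $\nabla v_p$, while $y'$ varies by a factor $1+O(\delta_p)$. By \eqref{app2},
\begin{align*}
\sum\mu_p\av{v_p}^2&=\frac{\delta_p}2(1+O(\delta_0))\int_0^1V_p^2\,dy+O(\delta_0D),\\
\sum\mu_p\av{v_p}&=\frac{\delta_p}2\Big(\beta_p+O(\delta_0)\int_0^1|V_p|\,dy\Big),\\
\sum(1-\lambda_p^2)|\nabla v_p|^2&=\frac{\delta_p}2(1+O(\delta_0))\int_0^1y(1-y)|\partial_yV_p|^2\,dy .
\end{align*}
The first formula gives $\delta_p\beta_p^2\lesssim G+D$.

By \eqref{dec1} and \eqref{dec2}, the shock contributes $\mu_p\av{v_p}^2-2\beta_p\mu_p\av{v_p}$ to $S_p$. Add three quarters of the dissipation of the $p$-th family and sum over $x$. Up to $O(\delta_0(G+D))$, the result is
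\[
\frac{\delta_p}2\Big(\int_0^1V_p^2\,dy-2\beta_p^2-\frac34\int_0^1y(1-y)|\partial_yV_p|^2\,dy\Big)\le-\frac{\delta_p}4\int_0^1V_p^2\,dy,
\]
where we used \eqref{poin}.

$\bullet$ {\bf Rarefactions and contacts.} A rarefaction contributes the good term $-\mu_p\av{v_p}^2$ to $S_p$. For a contact there is no such term, since $D\lambda_p\cdot r_p=0$. For any wave, the second term of $S_i$ with $i\ne p$ contributes $O(T)$.

$\bullet$ {\bf Coupling terms.} Since $(A-\lambda_j)r_p=(\lambda_p-\lambda_j)r_p$, the $p$-wave enters the third term of \eqref{Si} only through $j\ne p$. For $i\ne p$ the contribution is $O(T)$. For $i=p\in{\rm GNL}$ it is $O(\sqrt{GT})$. For $i=p\in{\rm LD}$ it equals $-2\av{v_p}\vartheta_p\mu_p$ by \eqref{shift}, and this cancels pointwise with the contribution of the contact to $-2\av{v_p}\ell_p\cdot R$. The remainders in \eqref{dec1} and \eqref{dec2} contribute $O(\delta_0(G+D+T)+\cR)$.

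$\bullet$ {\bf The error $\mathcal E$.} By \eqref{sob}, for every $p$,
\begin{equation}\label{cubic}
\sum\mu_p|v|_p|v|^2\le\Big(\sum\mu_p|v|_p^2\Big)^{1/2}\Big(\sum\mu_p\Big)^{1/2}\|v\|_{\ell^\infty}^2\lesssim\eps_1(G+D+T).
\end{equation}
Since $|\vartheta_p|\lesssim|v|_p$, this and Lemma \ref{lem:int} give
\[
\sum\big(\nu^2|v|^2+|R|^2+|R||v|^2+|\nabla\bar u||v|^2|v|_\circ\big)\lesssim(\delta_0+\eps_1)(G+D)+T+K+\cR .
\]
By Young's inequality and \eqref{sob}, for any $\kappa>0$,
\[
\sum\mathcal E\le\kappa D+C_\kappa\big((\delta_0+\eps_1)(G+D)+T+K+I+\cR\big).
\]
Now sum \eqref{id} over $i$ and $x$. Choosing first $\kappa$ and then $\eps_1,\delta_0$ small gives \eqref{lead}. Taking absolute values in the same estimates gives \eqref{Sabs}.
\end{proof}

\subsection{Weighted estimates}
For any bounded weight $a^n(x)$, summation by parts in \eqref{id} gives
\begin{equation}\label{weight}
\sum_{\Lambda_{n+1}}a^{n+1}e_i^{n+1}-\sum_{\Lambda_n}a^ne_i^n=\sum_{\Lambda_{n+1}}a^{n+1}S_i+\mathcal F_i[a],
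\end{equation}
where
\begin{align}
\mathcal F_i[a]&=\sum_{\Lambda_n}\big(\av{a^{n+1}}-a^n+\tilde\lambda_i\nabla a^{n+1}\big)e_i^n\label{F1}\\
&=\tfrac12\sum\big((a^+-a_L)(1+\tilde\lambda_{i,L})e_{i,L}+(a^+-a_R)(1-\tilde\lambda_{i,R})e_{i,R}\big).\label{F2}
\end{align}
By \eqref{Sabs}, the sum of $\mathcal F_i[a]$ over any interval of times is $O(\cM\sup|a|)$.

\begin{lemma}\label{lem:trace}
Let $(Y_n)_{n_0\le n\le n_1}$ have increments $\dot Y_n=Y_{n+1}-Y_n\in[-2,2]$. Suppose that, with a fixed sign and with $\kappa\in(0,1]$ and $b_n,h_n\ge0$,
\[
\pm\big(\lambda_i(\bar u^n(x))-\dot Y_n\big)\ge\kappa-b_n-h_n\qquad\text{for }|x-Y_n|\le5 .
\]
Then $\bar e_n:=\max_{|x-Y_n|\le5}e_i^n(x)$ satisfies
\[
\sum_{n\ge n_0}\bar e_n\lesssim\kappa^{-2}\Big(\cM+\sum_nb_n^2+\sum_nh_n\Big).
\]
\end{lemma}

\begin{proof}
Take the ramp $a^n(x)=\min\{1,\max\{0,(x-Y_n+1)/2\}\}$. The summand in \eqref{F1} is supported in $|x-Y_n|\le5$, and
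\[
\sum_{\Lambda_n}\big(\av{a^{n+1}}-a^n\big)=-\tfrac12\dot Y_n,\qquad\nabla a^{n+1}\ge0,\qquad\sum_{\Lambda_n}\nabla a^{n+1}=\tfrac12 .
\]
On this set $|e_i-\bar e_n|\lesssim(\bar e_nD)^{1/2}$, and $|v|e_i\lesssim(\bar e_nD)^{1/2}$ by \eqref{sob}. Hence
\[
\pm\mathcal F_i[a]\ge\tfrac12(\kappa-b_n-h_n)\bar e_n-C(\bar e_nD)^{1/2}.
\]
Sum over $n$, and use $\bar e_n\le1$ and Young's inequality.
\end{proof}

\begin{lemma}\label{lem:TKI}
We have $\sum_n(T+K+I)\lesssim(\delta_0+\eps_1^2)\cM$.
\end{lemma}

\begin{proof}
$\bullet$ {\bf Estimate of $T$.} Let $i\ne p$. For a shock, apply Lemma \ref{lem:trace} with $\kappa=c_1$ and $b=h=0$ to the paths $\sigma_pn+X_{p,n}+\alpha$. Then sum over $\alpha\in\Z$ against $\mu_p(\alpha)$. For a rarefaction, apply it to the characteristics of the Burgers solution, and integrate over their slopes, which fill an interval of length $\delta_p$. In both cases $\sum_n\sum\mu_p|v_i|^2\lesssim\delta_p\cM$.

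For a contact, put $\varsigma=\sigma_p+\vartheta_p$. If $a^+=\av a-\varsigma\nabla a$, then \eqref{F2} becomes
\begin{equation}\label{Fc}
\sum\nabla a\,\Big(-(1-\varsigma^2)\nabla e_i+\frac{1-\varsigma}2(\tilde\lambda_{i,L}-\varsigma)e_{i,L}+\frac{1+\varsigma}2(\tilde\lambda_{i,R}-\varsigma)e_{i,R}\Big).
\end{equation}
Take $a=s_p$. The differences $\tilde\lambda_i-\varsigma$ have a fixed sign and modulus at least $c_1$. Since $|\nabla e_i|\lesssim|v_i||\nabla v|$ and $\mu_p\le\delta_p$, we obtain the same bound.

$\bullet$ {\bf Estimate of $K$.} Take $i=p$ and $a=s_p^2$. Then $a^+=\av a-\varsigma\nabla a-(1-\varsigma^2)\mu_p^2$. So $\mathcal F_p[a]$ is at most the expression \eqref{Fc} minus $c\sum\mu_p^2|v_p|^2$. Here $|\nabla a|\le2\delta_p\mu_p$ and $|\tilde\lambda_p-\varsigma|\lesssim|v|_p+|\bar u-w_p|$. Using \eqref{cubic} and Lemma \ref{lem:int}, we get
\[
\sum_n\sum\mu_p^2|v_p|^2\lesssim\delta_p^2\cM+\delta_p\sum_n\big(\sqrt{KD}+G+D+T+\cR\big)\lesssim\delta_p\cM .
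\]

$\bullet$ {\bf Estimate of $I$.} Apart from the source, \eqref{id} moves the mass $e_i(x)$ to $x\pm1$ with probabilities $(1\pm\tilde\lambda_i(x))/2$. For $i<j$ and a small fixed $\kappa>0$, let
\[
\mathcal B_n=\sum_{x,x'\in\Lambda_n}\phi(x-x')\,e_i^n(x)e_j^n(x'),\qquad\phi(k)=\min\{1,e^{\kappa(k-2)}\}.
\]
Under independent moves, $x-x'$ changes by $0$ or $\pm2$. The probability of $-2$ exceeds that of $+2$ by $(\tilde\lambda_j(x')-\tilde\lambda_i(x))/2\ge c_1$. So the mean of $\phi$ never increases, and it decreases by a fixed amount when $|x-x'|\le2$. Therefore
\[
\mathcal B_{n+1}-\mathcal B_n+c\sum|v_i|^2|v_j|^2\lesssim\eps_1^2\big(\|S_i\|_{\ell^1}+\|S_j\|_{\ell^1}\big).
\]
Sum over $n$, and use $0\le\mathcal B_n\le\eps_1^2\cM$ and \eqref{Sabs}.
\end{proof}

\subsection{Proof of Proposition \ref{prop:apriori}}
It remains to bound $\cR$. Fix a shock $p$ and $\alpha\in\Z$, and let $Y_n=\sigma_pn+X_{p,n}+\alpha$. We claim that
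\begin{equation}\label{tail}
\sum_{n:\ c_1n\ge|\alpha|-1}\ \max_{|x-Y_n|\le5}|v^n(x)|^2\lesssim\delta_p^{-4}(1+\cM).
\end{equation}
The components $i\ne p$ were treated in the proof of Lemma \ref{lem:TKI}. If $i=p$ and $|\alpha|\le1/\delta_p$, then $\mu_p\gtrsim\delta_p^2$ near $Y_n$, and the claim follows from the definitions of $G$ and $D$. If $i=p$ and $|\alpha|>1/\delta_p$, then \eqref{app2}, \eqref{cor2} and the proof of Lemma \ref{lem:int} give, near $Y_n$,
\[
-\operatorname{sgn}(\alpha)\big(\lambda_p(\bar u^n)-\dot Y_n\big)\ge c\delta_p-|\beta_{p,n}|-C\sum_q\delta_qe^{-c\delta_qn}.
\]
Lemma \ref{lem:trace} then yields \eqref{tail}.

Along the edges $Y_n=(\sigma_p\pm c_1)n+X_{p,n}$, Lemma \ref{lem:trace} applies to every family, with $\kappa=c_1/2$ and $b=h=0$. By \eqref{cor2}, \eqref{tail} and the Cauchy--Schwarz inequality in $n$, the terms of $\sum_n\cR$ that contain $\varrho_p$, $\nabla z_p$ or $R_p^{\rm e}$ are $O(\delta_p^6(1+\cM))$. The terms that contain $\gamma$ are $O(\delta_0)$. Finally, by H\"older's inequality and \eqref{sob},
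\[
\sum_n\big(\|R^{\rm r}\|_{\ell^1}\|v\|_{\ell^\infty}+\|R^{\rm r}\|_{\ell^2}^2\big)\lesssim\delta_0^{1/4}(1+\cM^{1/4}).
\]
Thus $\sum_n\cR\lesssim\delta_0^{1/4}(1+\cM)$. Summing \eqref{lead} and using Lemma \ref{lem:TKI}, we obtain
\[
\cM\lesssim E_0+\delta_0^{1/4}+\big(\delta_0^{1/4}+\eps_1^2\big)\cM .
\]
As $\cM$ is finite, the last term can be absorbed. Together with $\delta_p\beta_p^2\lesssim G+D$, this proves \eqref{apriori}.\qed

\section{Proof of Proposition \ref{prop:cor} and Theorem \ref{thm:dsp}}\label{sec:cor}

We consider a single $p$-shock, and we set $X_n=X_0$ for $n<0$. In this section $a\preceq b$ means $a\le C\delta^{-C'}b$, with an exponent $C'$ that does not depend on $N$. Such losses will be compensated by the factor $\delta^N$ in \eqref{app}.

\subsection{Modulated signals}
Let $B$ be the Banach algebra of sequences $b:\Z\to\mathbb C$ with finite norm
\[
\|b\|_B=\|b\|_{\ell^\infty}+\|b(\cdot+1)-b\|_{\ell^2}.
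\]
Let $\fB=\ell^1(\Z;B)$, with convolution as its product. Put $\omega_k=k\pi(1-\sigma)$. For $b=(b_k)\in\fB$, define
\[
{\rm ev}_nb=\sum_ke^{i\omega_kn}b_k(n),\qquad(\sS b)_k(n)=e^{i\omega_k}b_k(n+1).
\]
Then ${\rm ev}_n$ is multiplicative, $\sS$ is an invertible isometry, and ${\rm ev}_n\sS={\rm ev}_{n+1}$. The \emph{lattice values} of a function $F:\R\to\fB^d$ are
\[
F[n,x]={\rm ev}_nF(\xi(n,x)).
\]
With the envelope $F^*(\xi)=\sup_{|\eta-\xi|\le3}\|F(\eta)\|$, we define two spaces of $C^3$ functions by the norms
\[
\|F\|_{\cY}=\sum_{j\le3}\|(\partial^jF)^*\|_{L^1},\qquad\|z\|_{\cZ}=\sum_{j\le3}\|(\partial^jz)^*\|_{L^2}+\|(\partial z)^*\|_{L^1}.
\]

Let $\tau=(e^{-i\pi X_n})_n\in B$. Let $\mathbf t\in\fB$ have $\tau$ as its component of index $1$, and no other component. Then $\|\mathbf t^l\|\preceq1+|l|$, and ${\rm ev}_n\mathbf t=e^{i\pi\xi(n,x)}$ for $x\in\Lambda_n$. Choose an even real function $\chi\in C_c^\infty(-0.6\pi,0.6\pi)$ with $\sum_l\chi(\zeta-\pi l)=1$, and define the \emph{folding}
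\[
F^\flat=\sum_{l\in\Z}\mathbf t^l\,\chi(-i\partial)\big(e^{-i\pi l\xi}F\big).
\]
Three integrations by parts bound the $l$-th Fourier piece by $C(1+|l|)^{-3}$ times a rapidly decaying kernel convolved with $\sum_{j\le3}\|\partial^jF\|$. So the series converges. The envelopes of $F^\flat$ and of its derivatives have $L^1$ norm $\preceq\|F\|_\cY$, and polynomial decay is preserved. The function $F^\flat$ has Fourier support in $|\zeta|\le0.6\pi$, and
\begin{equation}\label{fold}
F^\flat[n,x]=F[n,x]\qquad\text{for }x\in\Lambda_n .
\end{equation}

Write $A(\xi)=Df(\bar U(\xi))$. The linearized scheme and its integrated form are
\[
\cP z=\sS z(\cdot-\sigma)-\av z+\nabla(Az),\qquad\cQ Z=\sS Z(\cdot-\sigma)-\av Z+A\nabla Z .
\]
They satisfy $\cP\nabla=\nabla\cQ$. When $A$ is replaced by $A_\pm=A(\pm\infty)$, the two operators coincide, and we denote them by $\cP_\pm$. We fix a real function $\chi_+$, with limits $0$ and $1$ at $-\infty$ and $+\infty$, whose derivative is a Schwartz function with Fourier support in $|\zeta|\le0.1\pi$. We set $\chi_-=1-\chi_+$.

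\subsection{The integrated equation}
In an eigenbasis of $A_\pm$, the operator $\cP_\pm$ is diagonal. For the component with eigenvalue $\lambda$, let $M$ be the transition operator of the random walk that jumps by $\sigma\mp1$ with probability $(1\pm\lambda)/2$. Its drift $\sigma-\lambda$ has modulus at least $c\delta$. By Hoeffding's inequality, the walk spends an expected time $O(\delta^{-2})$ in any unit interval. Hence
\begin{equation}\label{Gpm}
\cG_\pm F(\xi)=\sum_{m\ge0}\sS^{-m-1}(M^mF)(\xi+\sigma)
\end{equation}
converges absolutely, and $\sup\|\cG_\pm F\|\preceq\|F^*\|_{L^1}$. On functions with integrable envelope, $\cP_\pm\cG_\pm=\cG_\pm\cP_\pm={\rm Id}$. The same holds with $\fB$ replaced by $\fB_2=\ell^1(\Z;\ell^2(\Z))$.

\begin{lemma}\label{lem:max}
For $F\in\cY$ there is a solution $Z$ of $\cQ Z=F^\flat$, linear in $F$, with $\sup\|\partial^jZ\|\preceq\|F\|_\cY$ for $j\le4$. Moreover,
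\begin{equation}\label{split}
\chi_\pm Z=\cG_\pm(\chi_\pm F^\flat+H_\pm),\qquad\|\partial^jH_\pm(\xi)\|\preceq(1+|\xi|)^{-8}\|F\|_\cY\quad(j\le3).
\end{equation}
\end{lemma}

\begin{proof}
Let $M_i$ be the transition operator of the chain that jumps from $\xi$ by $\sigma\mp1$ with probability $(1\pm\lambda_i(\bar U(\xi)))/2$. We claim that, for $\phi\ge0$,
\begin{equation}\label{occ}
\sum_mM_i^m\phi\lesssim\|\phi^*\|_{L^1}\quad(i\ne p),\qquad\sum_mM_p^m\phi\lesssim\delta^{-2}\sum_{\alpha\in\Z}\ \sup_{\delta\xi\in[\alpha,\alpha+1]}\phi(\xi).
\end{equation}
For $i\ne p$ the drift has one sign and is bounded away from zero, so the claim follows from Azuma's inequality.

For $i=p$, put $t=\delta\xi$ and $b(t)=y(\xi)-\frac12$. By \eqref{app2}, a jump has mean $\delta b+O(\delta^2)$ and second moment $1-\sigma^2+O(\delta)$. Let $w(t)=1/\cosh(\kappa(t-\alpha))$, with $\kappa$ small and fixed, and solve
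\[
\tfrac12(1-\sigma^2)\Phi''+b\,\Phi'=-w,\qquad\Phi(0)=\Phi'(0)=0 .
\]
For $s$ between $0$ and $t$ we have $\int_s^tb\ge c|t-s|-C$. Variation of constants then gives $|\Phi'|+|\Phi''|+|\Phi'''|\lesssim w$, and so $|\Phi|\lesssim1$. By Taylor's formula,
\[
(1-M_p)\Phi(\delta\,\cdot)\ge\tfrac12\delta^2w(\delta\,\cdot).
\]
Applying $M_p^m$ and summing over $m$ proves \eqref{occ}.

Normalize the eigenvectors of $A(\xi)$ so that $\ell_i\cdot r_i'=0$, and set $Y_i(\xi)=\ell_i(\xi)\cdot Z(\xi-\sigma)$. The equation $\cQ Z=F^\flat$ becomes
\[
\sS Y_i=M_iY_i+\sum_{j,\pm}c^\pm_{ij}\,Y_j(\cdot+\sigma\mp1)+\ell_i\cdot F^\flat,\qquad
c_{ij}^\pm=\frac{1\pm\lambda_i}2\,\ell_i\cdot\big(r_j(\cdot+\sigma\mp1)-r_j\big).
\]
Here $|c_{ij}^\pm|\lesssim\mu$ and $|c_{pp}^\pm|\lesssim\delta\mu$, where $\mu\lesssim\delta^2e^{-c\delta|\xi|}$. Apply $\sum_m\sS^{-m-1}M_i^m$. This gives an equation $Y=\mathcal KY+Y^0$, with $\sup\|Y^0\|\preceq\|(F^\flat)^*\|_{L^1}$. By \eqref{occ}, the blocks of $\mathcal K$ satisfy, in the supremum norm,
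\[
\|\mathcal K_{ij}\|\lesssim\delta\quad(i\ne p),\qquad\|\mathcal K_{pp}\|\lesssim\delta,\qquad\|\mathcal K_{pj}\|\lesssim1 .
\]
Thus $\|\mathcal K^2\|\lesssim\delta$, and the Neumann series defines $Z$.

For the remaining assertions, replace $\sS$ by $\sS/\theta$ with $\frac12<\theta<1$. The bounds above are uniform in $\theta$, and now $\cQ$ and $\cP_\pm$ are invertible on bounded functions. Taking difference quotients shows that each derivative of the solution $Z^\theta$ solves the differentiated equation. The additional source terms are products of lower derivatives of $Z^\theta$ with derivatives of $A$, which have integrable envelopes. By induction, $\sup\|\partial^jZ^\theta\|\preceq\|F\|_\cY$ for $j\le5$.

Set $H_\pm=\cP_\pm(\chi_\pm Z)-\chi_\pm\cQ Z$. Every term of $H_\pm$ contains a difference of two translates of $\chi_\pm$, or the factor $\chi_\pm(A-A_\pm)$. This gives the decay in \eqref{split}. The identity in \eqref{split} holds for $\theta<1$ by uniqueness. As $\theta\uparrow1$, all the series converge pointwise by domination, and the lemma follows.
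\end{proof}

\subsection{The far field}
The next lemma is uniform in the frequencies $\omega_k$. This is why no arithmetic condition on $\sigma$ is needed.

\begin{lemma}\label{lem:far}
There are linear maps $\cJ_\pm$, defined on functions $F\in\cY$ with Fourier support in $|\zeta|\le0.7\pi$, such that $\|\cJ_\pm F\|_\cZ\preceq\|F\|_\cY$ and
\[
\cP_\pm\cJ_\pm F=\nabla F+\Xi,\qquad\cJ_\pm F=\nabla\cG_\pm F+\cG_\pm\Xi .
\]
The function $\Xi$ takes values in $\fB_2^d$. In that norm, $\|\Xi^*\|_{L^1}+\|(\partial\Xi)^*\|_{L^1}\preceq\|F\|_\cY$.
\end{lemma}

\begin{proof}
It suffices to treat one eigenvalue $\lambda$ and one mode $k$, with bounds in terms of $\|F_k\|_{L^1(\R;B)}$ that are uniform in $k$. Let $\omega\in[-\pi,\pi]$ be congruent to $\omega_k$. Put $\kappa=\lambda-\sigma$, so that $c\delta\le|\kappa|\le2$. On signals that do not depend on $n$, the operator $\cP_\pm$ has the symbol
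\[
P_\omega(\zeta)=e^{-i\sigma\zeta}\big(e^{i\omega}-e^{-i\kappa\zeta}\Theta(\zeta)\big),\qquad\Theta(\zeta)=e^{i\lambda\zeta}(\cos\zeta-i\lambda\sin\zeta).
\]
For $|\zeta|\le0.8\pi$ we have $\Theta=1+O(\zeta^2)$ and $|\Theta|\le e^{-c\zeta^2}$. Hence
\begin{equation}\label{symb}
|P_\omega(\zeta)|\gtrsim\zeta^2+|\omega+\kappa\zeta| .
\end{equation}
All multipliers below include a fixed even cutoff, supported in $|\zeta|<0.8\pi$ and equal to $1$ on $|\zeta|\le0.7\pi$. Let $\psi$ be smooth and even, equal to $1$ on $[-1,1]$ and to $0$ outside $[-2,2]$. Set
\[
\psi_{\rm lo}=\psi(8\zeta/\omega),\qquad\psi_{\rm hi}=1-\psi\big(\kappa\zeta/(2\omega)\big),\qquad\psi_{\rm res}=1-\psi_{\rm lo}-\psi_{\rm hi}.
\]
If $\omega=0$, take $\psi_{\rm hi}=1$ and the other two equal to zero.

$\bullet$ {\bf Resonant band.} Here we solve exactly, by setting $z_{\rm res}=\nabla\cG_\pm\psi_{\rm res}(-i\partial)F$. By \eqref{Gpm},
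\[
z_{\rm res}=\sum_m\sS^{-m-1}k_m*F,\qquad\hat k_m=e^{-i\kappa m\zeta}\,\Theta^me^{i\sigma\zeta}\,i\sin\zeta\ \psi_{\rm res}.
\]
The symbol is supported in $|\omega|/8\le|\zeta|\le4|\omega/\kappa|$. There $|\partial^j\Theta^m|\lesssim|\zeta|^{-j}e^{-cm\zeta^2}$ for $j\le2$. Two integrations by parts give
\[
|\partial^jk_m(\xi)|\preceq|\omega|^{2+j}e^{-cm\omega^2}\big(1+|\omega||\xi-\kappa m|\big)^{-2}\qquad(j\le3).
\]
Therefore $\sum_m(\partial^jk_m)^*$ has $L^\infty$ norm $\preceq|\omega|^{j+1}$ and $L^1$ norm $\preceq|\omega|^{j-1}$. Its $L^2$ norm is then $\preceq1$, and for $j=1$ so is its $L^1$ norm. Young's inequality gives the required bound for $z_{\rm res}$ in $\cZ$.

$\bullet$ {\bf Other frequencies.} Here we freeze the signal, and set $z_{\rm nr}=m(-i\partial)F$ with
\[
m=(\psi_{\rm lo}+\psi_{\rm hi})\,\frac{i\sin\zeta}{P_\omega}.
\]
We claim that the kernel of $m$ has $L^1$ norm $\preceq1$. By \eqref{symb}, the low part is a compactly supported function of $\zeta/\omega$ with bounded derivatives. For the high part, write
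\[
\frac1{P_\omega}=\frac1{P_0}-\frac{(e^{i\omega}-1)e^{-i\sigma\zeta}}{P_0P_\omega}.
\]
The symbol $\sin\zeta/P_0$ is smooth with derivatives $\preceq1$, and $1-\psi_{\rm hi}$ has a kernel of bounded $L^1$ norm. On the support of $\psi_{\rm hi}$ we have $|P_0|,|P_\omega|\gtrsim|\kappa\zeta|$. So the second term yields a symbol whose $j$-th derivative is $\preceq|\omega||\zeta|^{-1-j}$ for $j\le2$. Its dyadic piece at $|\zeta|\sim2^{-l}\gtrsim|\omega|$ has a kernel of $L^1$ norm $\preceq2^l|\omega|$, and these norms sum to $\preceq1$. This proves the claim.

Since $m$ has compact support, the envelopes of its kernel and of the derivatives of its kernel obey the same bound. Thus $z_{\rm nr}$ is bounded in $\cY\subset\cZ$. The error caused by freezing is
\[
\Xi(\xi)(n)=e^{i\omega}\big(z_{\rm nr}(\xi-\sigma)(n+1)-z_{\rm nr}(\xi-\sigma)(n)\big),
\]
and its $\ell^2$ norm in $n$ is controlled by the norm of $B$. We set $\cJ_\pm F=z_{\rm res}+z_{\rm nr}$. The second identity of the lemma follows from $\cG_\pm\cP_\pm z_{\rm nr}=z_{\rm nr}$.
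\end{proof}

\subsection{Matching}

\begin{lemma}\label{lem:lin}
There is a linear map $\cJ:\cY\to\cZ$ of norm $\preceq1$ with the following property. The values $(\cP\cJ F-\nabla F)[n,x]$, for $x\in\Lambda_{n+1}$, have $\|\cdot\|_{1,2}$ norm $\preceq\|F\|_\cY$. They vanish if $X$ and all components of $F$ are constant in $n$.
\end{lemma}

\begin{proof}
We may assume $\|F\|_\cY=1$. With $Z$ and $H_\pm$ from Lemma \ref{lem:max}, define
\[
z_\pm=\nabla(\chi_\pm Z),\qquad\tilde z_\pm=\cJ_\pm(\chi_\pm F^\flat+H_\pm^\flat),\qquad d_\pm=\tilde z_\pm-z_\pm,
\]
and
\[
\cJ F=\sum_\pm(\chi_\mp z_\pm+\chi_\pm\tilde z_\pm)=\nabla Z+\sum_\pm\chi_\pm d_\pm .
\]
The functions $\chi_\mp z_\pm$ decay rapidly. So the first expression and Lemma \ref{lem:far} give the bound in $\cZ$.

Let $\tilde H_\pm=H^\flat_\pm-H_\pm$. Its lattice values on $\Lambda_n$ vanish, by \eqref{fold}. By \eqref{split} and Lemma \ref{lem:far},
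\begin{equation}\label{dpm}
d_\pm=\cG_\pm\Xi_\pm+\nabla\cG_\pm\tilde H_\pm,\qquad\cP_\pm d_\pm=\Xi_\pm+\nabla\tilde H_\pm .
\end{equation}
We claim that, for every $\alpha\in\Z$,
\begin{equation}\label{loc}
\Big(\sum_{n,\ x\in\Lambda_n:\ \xi\in[\alpha,\alpha+1)}|d_\pm[n,x]|^2\Big)^{1/2}\preceq(1+|\alpha|)^2 .
\end{equation}
The function $\cG_\pm\Xi_\pm$ and its derivative are bounded in $\fB_2^d$. Its contribution is therefore $\preceq1$, by the Sobolev inequality on $[\alpha,\alpha+1]$.

By \eqref{Gpm}, the $m$-th term of $(\nabla\cG_\pm\tilde H_\pm)[n,x]$ involves only values ${\rm ev}_{n'}\tilde H_\pm(\eta)$ with
\[
n'=n-m-1,\qquad\eta=x'-\sigma n'-X_n,\qquad x'\in\Lambda_{n'} .
\]
The function ${\rm ev}_{n'}\tilde H_\pm$ vanishes at $\eta+X_n-X_{n'}$. Distinguishing whether $|X_n-X_{n'}|\le1$ or not, we find
\[
|{\rm ev}_{n'}\tilde H_\pm(\eta)|\preceq|X_n-X_{n-m-1}|\,(1+|\eta|)^{-8}.
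\]
The first factor has $\ell^2$ norm in $n$ at most $(m+1)\|\beta\|_{\ell^2}$. For $m\ge C(1+|\alpha|)/\delta$, the mean of the second factor over the random walk is $O((\delta m)^{-8}+e^{-c\delta^2m})$, by Hoeffding's inequality. Summing over $m$ proves \eqref{loc}.

Finally,
\[
\cP\cJ F-\nabla F=\nabla(F^\flat-F)+\sum_\pm\chi_\pm(\cdot-\sigma)\,\cP_\pm d_\pm+\sum_\pm\big(\cP(\chi_\pm d_\pm)-\chi_\pm(\cdot-\sigma)\,\cP_\pm d_\pm\big).
\]
Evaluate this at $x\in\Lambda_{n+1}$. The terms $\nabla(F^\flat-F)$ and $\nabla\tilde H_\pm$ vanish. The term $\Xi_\pm$ is bounded by Lemma \ref{lem:far} and the Sobolev inequality. In the last sum the terms with $\sS$ cancel. What remains is a combination of $d_\pm[n,x-1]$ and $d_\pm[n,x+1]$ with coefficients $\preceq(1+|\xi|)^{-8}$, to which \eqref{loc} applies.

If $X$ and $F$ are constant in $n$, then $\Xi_\pm=0$ and $\beta=0$, so every term vanishes.
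\end{proof}

\subsection{Conclusion}
$\bullet$ {\bf Construction of the corrector.} Since $f$ is analytic and $\fB$ is a commutative Banach algebra, the expression
\[
\mathcal N(z)=f(\bar U+z)-f(\bar U)-Az
\]
is defined for small $z\in\cZ$. By the Cauchy--Schwarz inequality,
\[
\|\mathcal N(z)-\mathcal N(z')\|_\cY\lesssim(\|z\|_\cZ+\|z'\|_\cZ)\|z-z'\|_\cZ .
\]
We view $g$ as a multiple of the unit of $\fB$, so that $\|g\|_\cY\lesssim\delta^{N-1}$. For $N$ large and then $\delta$ small, the equation
\begin{equation}\label{fix}
z=-\cJ\big(g+\mathcal N(z)\big)
\end{equation}
has a unique solution in the ball $\|z\|_\cZ\le\delta^{N/2}$, by the contraction principle. Set $z^n(x)=z[n,x]$.

Every operation in \eqref{fix} commutes with the involution $b_k\mapsto\overline{b_{-k}}$, so $z^n$ is real. The only term containing $\sS$ that enters the construction is $\sS Z(\cdot-\sigma)$ in $H_\pm$, and it equals $\av Z-A\nabla Z+F^\flat$. So every operation uses only present and past values of the signals, and $z^n$ depends only on $X_0,\dots,X_n$.

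For $x\in\Lambda_{n+1}$ and $\xi=\xi(n,x)$ we have $z^{n+1}(x)={\rm ev}_n\sS z(\xi-\sigma-\beta_n)$. By \eqref{app}, the identity \eqref{cor1} holds with
\[
\varrho^n=\big(\cP z+\nabla(g+\mathcal N(z))\big)[n,x]+O\big(|\beta_n|\,(\partial z)^*(\xi)\big).
\]
By Lemma \ref{lem:lin}, the left side of \eqref{cor2} is $\preceq\delta^{N/2}$. This proves \eqref{cor2} for large $N$.

$\bullet$ {\bf Proof of Theorem \ref{thm:dsp}.} For $X\equiv0$, the solution $z^\circ$ of \eqref{fix} has components $z^\circ_k(\xi)$ that are constant in $n$. Define
\[
U(\xi)=\bar U(\xi)+\sum_ke^{i\pi k\xi}z_k^\circ(\xi).
\]
This function is continuous. The difference $U-\bar U$ belongs to $L^2$, tends to zero at infinity, and is $O(\delta^{10})$.

Let $X$ be any constant sequence. The map $b_k\mapsto\tau^kb_k$ is an isometric automorphism of $\fB$. It commutes with $\sS$ and carries the folding for $0$ into the folding for $X$. So the solution of \eqref{fix} is $(\tau^kz_k^\circ)_k$, and $\tilde w^n(x)=U(x-\sigma n-X)$. In this case $\varrho=0$, by Lemma \ref{lem:lin}. As the constant $X$ is arbitrary, \eqref{DSP} holds at every real $\xi$. The expansion of $U$ follows from \eqref{app2}.

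$\bullet$ {\bf Convergence to the profile.} Now let $X$ be general. Let $\bar B$ be the completion of $B$ for the seminorm $\limsup_{n\to+\infty}|b(n)|$, after dividing out its kernel. The construction of $\cJ$ and its bound from $\cY$ to $\cZ$ use only three facts: $B$ is a Banach algebra, the time shift is an isometry, and $\|\tau^l\|\preceq1+|l|$. They therefore apply over $\bar B$, and they commute with the natural map $B\to\bar B$. Hence the image of $z$ is the unique small solution of \eqref{fix} over $\bar B$.

On $\bar B$ the time shift is the identity, because increments of elements of $B$ tend to zero. As for constant $X$, it follows that $(\tau^kz_k^\circ)_k$ solves \eqref{fix} over $\bar B$. By uniqueness,
\[
z_k(\xi)(n)-e^{-i\pi kX_n}z_k^\circ(\xi)\to0\quad\text{as }n\to\infty,\text{ for all }k\text{ and }\xi .
\]
Multiply by $e^{i\omega_kn}$ and sum over $k$, using dominated convergence. The resulting functions of $\xi$ are equicontinuous and uniformly small at infinity, so they tend to zero uniformly. On $\Lambda_n$ they coincide with $\tilde w^n-U(\xi)$. This completes the proof of Proposition \ref{prop:cor}.\qed

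\end{document}
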